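\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\Fock}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\arccot}{\operatorname{arccot}}

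\title{Sharp isoperimetry for free Gaussian algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\M,\tau)$ be generated by a free semicircular family, let $\E$ be its
Ornstein--Uhlenbeck Dirichlet form, and let $\Phi$ be the distribution function
of the semicircle law. We prove the free analogue of the Gaussian isoperimetric
inequality: if $x=x^*\in\M$ is $1$-Lipschitz, $|a|<2$ and $r\geq0$, then
\[
 \tau(\1_{x\leq\lambda})\geq\Phi(a)
 \quad\Longrightarrow\quad
 \tau(\1_{x\leq\lambda+r})\geq\Phi(a+r).
\]
We deduce it from a sharp inequality of Bobkov type,
\[
 \I\bigl(\tau(v(x))\bigr)\leq\tau(\sin^2x)+\tfrac14\E(e^{2ix}),
\]
whose extremizers we determine. Here $v(\theta)$ is the normalized volume of a cap
of radius $\theta$ in $S^3$, and $\I(v(\theta))=\sin^2\theta$. For small $x$ this
becomes the cubic estimate from which optimal hypercontractivity follows. The main
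ingredient is an exact formula for $\tau(v(x))$ modulo $1$.

Both inequalities allow matrix coefficients. They hold with sharp constants for
uniformly convex free Gibbs laws, and with explicit constants for free groups. In
particular, the spectral density of every nonconstant self-adjoint polynomial in
free semicircular or Haar unitary elements is bounded below on compact subsets of
the interior of its support.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sect:intro}

The logarithmic Sobolev inequality of Gross \cite{Gro75}, and with it Gaussian
hypercontractivity, is a consequence of a stronger geometric statement. This is the
isoperimetric inequality of Borell \cite{Bor75} and Sudakov--Tsirelson \cite{ST74},
which says that half-spaces have the smallest neighborhoods among sets of given
Gaussian measure. Bobkov \cite{Bob97} found its functional form, from which Gross's
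inequality is obtained as a limit (see \cite{Led99}), and Bakry and Ledoux
\cite{BL96} extended it to uniformly convex potentials.

In noncommutative analysis the sharp theory has reached the level of Gross's
inequality. After the work of Carlen--Lieb \cite{CL93} and Biane \cite{Bia97} on
Gaussian algebras, optimal constants were recently obtained for free groups by Xie
and Zhang \cite{XZ26} and for the free orthogonal quantum groups $O_N^+$ by Zhang
\cite{Zha26}. See \cite{Yao26a,Yao26b} for another approach, and \cite{CGP26} for
a free Bakry--\'Emery criterion. We know of no sharp isoperimetric inequality in
these settings. Zhang's proof suggests where to look for one. It rests on a bound
for third moments, and for $N=2$ this bound comes from a conformal inequality on
the sphere $S^3$. As $N\to\infty$, the rescaled generators of $O_N^+$ become a free
semicircular family \cite{BC07}. We show that in this limit the third-moment bound
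is the small-volume case of an isoperimetric inequality, whose profile is exactly
that of $S^3$.

Let $(s_i)_{i\in I}$ be a finite or countable free family of standard semicircular
elements, generating $(\M,\tau)$. Their common law $\sigma$ has distribution
function $\Phi$ and density $\frac1{2\pi}\sqrt{4-t^2}$ on $[-2,2]$. For $k\geq1$,
equip $\M_k=M_k(\C)\otimes\M$ with the unnormalized trace $\tau_k=\Tr\otimes\tau$.
For $x=x^*\in\M_k$, let $\mu_x$ be the spectral measure of $x$ with respect to
$\tau_k$. It has total mass $k$.

Let $\partial_i$ be the free difference quotients \cite{Voi98}, so that
$\partial_is_j=\delta_{ij}1\otimes1$. We identify $a\otimes b$ with the operator
$aP_\Omega b$ on $L_2(\M)$, where $P_\Omega$ projects onto the constants. Thus
$\partial_i$ takes values in the Hilbert--Schmidt class $S_2$. Put
\[
 \E(x)=\sum_i\|\partial_ix\|_{S_2}^2,
 \qquad
 \D_k=\{x\in\M_k:\E(x)<\infty\}.
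\]
This is the Dirichlet form of the free Ornstein--Uhlenbeck semigroup. For
$x\in\D_k$, the \emph{Lipschitz constant} $\Lip(x)$ is the least $L\in[0,\infty]$
such that
\begin{equation}\label{eq:lip}
 \sum_i\|a(\partial_ix)b\|_{S_2}^2\leq L^2\|a\|_2^2\|b\|_2^2,
 \qquad a,b\in\M_k .
\end{equation}
It is finite for polynomials, and $\Lip(s_i)=1$. For $k=1$, its square is at most
the norm of $\sum_i(\partial_ix)(\partial_ix)^*$ in $\M\bar\otimes\M^{\mathrm{op}}$.

\subsection{The sharp isoperimetric inequality}

\begin{theorem}[Sharp isoperimetric inequality]\label{thm:iso}
Let $x=x^*\in\D_k$ and $L=\Lip(x)<\infty$. There are nondecreasing $L$-Lipschitz
functions $F_1,\dots,F_k$ on $[-2,2]$, with $F_j(2)\leq F_{j+1}(-2)$, such that
\begin{equation}\label{eq:bands}
 \mu_x=\sum_{j=1}^k(F_j)_*\sigma .
\end{equation}
In particular, if $k=1$ and $L\leq1$, then for $|a|<2$, $\lambda\in\R$ and
$r\geq0$,
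\begin{equation}\label{eq:iso}
 \tau(\1_{x\leq\lambda})\geq\Phi(a)
 \quad\Longrightarrow\quad
 \tau(\1_{x\leq\lambda+r})\geq\Phi(a+r).
\end{equation}
Both inequalities in \eqref{eq:iso} are equalities for $x=s_i$ and $\lambda=a$.
\end{theorem}

If the semicircle law is replaced by the normal law, \eqref{eq:iso} is the
theorem of Borell and Sudakov--Tsirelson, written in terms of Lipschitz functions.
The matrix statement also has a classical counterpart. For a linear pencil
$x=A_0\otimes1+\sum_iA_i\otimes s_i$ with self-adjoint coefficients,
\begin{equation}\label{eq:weak-variance}
 \Lip(x)^2\leq\sigma_*^2:=\sup_{\|\xi\|=\|\eta\|=1}
 \sum_i|\langle\xi,A_i\eta\rangle|^2,
\end{equation}
where $\sigma_*$ is the weak variance parameter of \cite{BBvH23}. When the $s_i$
are replaced by independent normal variables, the law of the $j$-th eigenvalue is
a $\sigma_*$-Lipschitz image of the normal law. By \eqref{eq:bands}, the $j$-th
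unit of spectral mass of the free model is a $\sigma_*$-Lipschitz image of the
semicircle law.

\begin{corollary}[Lower bounds for spectral densities]\label{cor:density}
Let $x=x^*\in\D_1$ and $0<L=\Lip(x)<\infty$. Then the spectrum of $x$ is an
interval $[\lambda_-,\lambda_+]$, and the following hold.
\begin{enumerate}
\item On each compact subset of $(\lambda_-,\lambda_+)$, the density of the
absolutely continuous part of $\mu_x$ is essentially bounded below by a positive
constant.
\item For $r\geq0$, the intervals $[\lambda_-,\lambda_-+r]$ and
$[\lambda_+-r,\lambda_+]$ each have $\mu_x$-measure at least $\Phi(-2+r/L)$.
\item $\lambda_+-\lambda_-\leq4L$, with equality if and only if $x$ is an affine
function of the $s_i$.
\end{enumerate}
\end{corollary}

Connectedness of the spectrum goes back to Pimsner and Voiculescu \cite{PV82}.
More generally, it is known that a gap in the spectrum of a matrix polynomial can
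only occur at an integer value of the cumulative mass \cite{HST06,AEK20}. For
scalar polynomials, the measure $\mu_x$ is known to have an algebraic Cauchy
transform and no atoms \cite{SS15}, and a H\"older continuous distribution function
\cite{BM20}. Square-root edges were established for most quadratic polynomials in
\cite{FKN24}. The lower bounds above appear to be new for general polynomials. They
show that the limiting density of a scalar polynomial in GUE matrices cannot vanish
at an interior point, and that it vanishes at most like a square root at the edges.
With matrix coefficients, \eqref{eq:bands} confines cusps, as well as gaps, to
integer values of the cumulative mass.

\subsection{The sharp Bobkov inequality}

Define an increasing homeomorphism $v$ of $\R$, and a function $\I$ on $\R$, by
\[
 v(\theta)=\frac{\theta-\sin\theta\cos\theta}{\pi},
 \qquad
 \I(v(\theta))=\sin^2\theta .
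\]
Since $v(\theta+\pi)=v(\theta)+1$, the function $\I$ has period $1$. A cap of
radius $\theta$ in $S^3$ has normalized volume $v(\theta)$ and boundary area
$4\pi\sin^2\theta$. So on $[0,1]$, $\I$ is the isoperimetric profile of $S^3$ up
to a constant factor.

\begin{theorem}[Sharp Bobkov inequality]\label{thm:bobkov}
For every $k\geq1$ and every $x=x^*\in\D_k$,
\begin{equation}\label{eq:bobkov}
 \I\bigl(\tau_k(v(x))\bigr)\leq\tau_k(\sin^2x)+\frac14\E(e^{2ix}),
\end{equation}
and the constant $\frac14$ is optimal. For $k=1$, equality holds if and only if
$e^{2ix}=1$ or $e^{2ix}=(\ell+i)(\ell-i)^{-1}$, where
$\ell=\beta+\sum_i\alpha_is_i$ with $\beta\in\R$ and $\alpha\in\ell_2(I;\R)$.
\end{theorem}

In terms of $f=v(x)$, the inequality bounds $\I(\tau(f))-\tau(\I(f))$ by a gradient
term, as Bobkov's does. The extremizers $v(\arccot\ell)$ take the place of the
normal distribution function composed with an affine map. Throughout, $\arccot$
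takes values in $(0,\pi)$.

The inequality has two limiting cases. The first concerns projections $p\in\M$.
Define their perimeter by relaxation:
\[
 \Per(p)=\inf\Bigl\{\liminf_{n\to\infty}\tfrac14\E(e^{2ix_n}):
 x_n=x_n^*\in\D_1,\ \|x_n-\pi p\|_2\to0\Bigr\}.
\]
The second concerns elements of small norm.

\begin{corollary}\label{cor:limits}
Every projection $p\in\M$ satisfies $\Per(p)\geq\I(\tau(p))$, with equality for the
half-spaces $p=\1_{s_i\leq a}$. Moreover, every $x=x^*\in\D_1$ satisfies
\begin{equation}\label{eq:cubic}
 |\tau(x^3)|\leq\bigl(\|x\|_2^2+\E(x)\bigr)^{3/2}.
\end{equation}
\end{corollary}

Inequality \eqref{eq:cubic} is the free Gaussian form of the critical cubic
estimate in \cite[Section~7]{Zha26}. It is shown there that such an estimate yields
the centered third-moment bound, and then the sharp Beckner and logarithmic Sobolev
inequalities and optimal hypercontractivity. Theorem~\ref{thm:bobkov} therefore
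stands to Biane's free hypercontractivity theorem as Bobkov's inequality stands to
Gross's.

The proof has two ingredients. The first is a second representation $\pi'$ of $\M$
on $L_2(\M)$, vanishing on the constants, such that $q(x)=x-\pi'(x)$ satisfies
\[
 \|q(x)\|_{S_2}^2=\|x\|_2^2+\E(x),
 \qquad
 \Tr\bigl(q(x)q(y)q(z)\bigr)=\tau(xyz).
\]
This pair of representations is the Fock space version of the Fredholm module used
for free groups in \cite{Cun83,JV84,Con85}. The cubic identity is an exact form of
the matrix bounds for third moments in \cite{XZ26,Zha26}.

The second ingredient is a volume formula. If $e^{2i\theta_j}$ are the eigenvalues
of the unitary $e^{-2i\pi'(x)}e^{2ix}$, then
\[
 \sum_jv(\theta_j)\equiv\tau(v(x))\pmod1,
 \qquad
 \sum_j\sin^2\theta_j=\tau(\sin^2x)+\frac14\E(e^{2ix}).
\]
One may view the first identity as an extension, from projections to arbitrary
self-adjoint elements, of the index formula $\Tr(P-Q)^3\in\Z$ of
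\cite{Con85,ASS94}. It attaches to $x$ a family of signed caps in $S^3$ with known
total volume and total area. Inequality \eqref{eq:bobkov} then says that one cap
encloses this volume with no more area than several.

\subsection{Convex potentials and free groups}

Let $V=V^*\in\C\langle X_1,\dots,X_n\rangle$ and $K>0$. We call $V$
\emph{$K$-convex} if $Y\mapsto\tau(V(Y))-\frac K2\sum_j\|Y_j\|_2^2$ is convex on
self-adjoint $n$-tuples in every tracial von Neumann algebra. Let $DV$ be the
cyclic gradient and $S$ an $n$-dimensional free Brownian motion. By a \emph{free
Gibbs law} for $V$ we mean the law of a stationary solution, in bounded operators,
of the Langevin equation
\begin{equation}\label{eq:langevin}
 dZ_t=-\tfrac12DV(Z_t)\,dt+dS_t .
\end{equation}
See \cite{BS01,GS09,DGS17} for existence and for the relation with matrix models.
For a self-adjoint tuple $Z$, we define $\E_Z$ and $\Lip_Z$ as above, using the free
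difference quotients in the variables $X_j$, evaluated at $Z$.

\begin{theorem}[Uniformly convex potentials]\label{thm:gibbs}
Let $V$ be $K$-convex and let $Z$ have a free Gibbs law for $V$. Let
$P=P^*\in M_k(\C)\otimes\C\langle X_1,\dots,X_n\rangle$ and $x=P(Z)$. Then, for
every real $C^1$ function $f$,
\begin{equation}\label{eq:gibbs}
 \I\bigl(\tau_k(v(f(x)))\bigr)
 \leq\tau_k(\sin^2f(x))+\frac1{4K}\E_Z(e^{2if(P)}).
\end{equation}
Moreover, the decomposition \eqref{eq:bands} holds with $L=K^{-1/2}\Lip_Z(P)$. Both
constants are optimal for $V=\frac K2\sum_jX_j^2$.
\end{theorem}

This is the free counterpart of the theorem of Bakry and Ledoux \cite{BL96}. It
gives a quantitative form of the connectedness of spectra proved for convex
potentials by Guionnet and Shlyakhtenko \cite{GS09}.

For a free group $\F$ and $y=\sum_g\hat y(g)\otimes\lambda_g\in
M_k(\C)\otimes L(\F)$, put $\E_\F(y)=\sum_g|g|\,\|\hat y(g)\|_{S_2}^2$. This is the
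Dirichlet form of the Poisson semigroup.

\begin{theorem}[Free groups]\label{thm:group}
Let $x=x^*\in M_k(\C)\otimes L(\F)$ and $\E_\F(x)<\infty$. Then
\[
 \I\bigl(\tau_k(v(x))\bigr)\leq\tau_k(\sin^2x)+\E_\F(e^{2ix}).
\]
If $\hat x$ is finitely supported, then \eqref{eq:bands} holds with
$L=2\sum_g|g|\,\|\hat x(g)\|$.
\end{theorem}

The constants in Theorem~\ref{thm:group} are not claimed to be optimal. We also
leave open the case of $O_N^+$ with $N$ finite, where we have no substitute for
$\pi'$.

\subsection{Organization}

Section~\ref{sect:prelim} sets up the Fock space and records the properties of
$\I$. The volume formula is proved in Section~\ref{sect:volume}. It gives the
Bobkov inequality in Section~\ref{sect:bobkov}, from which the isoperimetric
inequality is deduced in Section~\ref{sect:iso}. Convex potentials and free groups
are treated in Sections~\ref{sect:gibbs} and~\ref{sect:group}. The appendix
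contains a lemma on regularized determinants.

\section{Preliminaries}\label{sect:prelim}

\subsection{The Fock space}

Let $\Fock$ be the Hilbert space with orthonormal basis $(e_w)$ indexed by the
finite words in $I$, and put $\Omega=e_\emptyset$. We write $|w|$ for the length of
$w$ and $\bar w$ for the reversed word. The left and right creation operators are
$l_ie_w=e_{iw}$ and $r_ie_w=e_{wi}$. We take $s_i=l_i+l_i^*$ and
$\tau=\langle\Omega,\cdot\,\Omega\rangle$, so that $L_2(\M)=\Fock$.

Write $l_w=l_{w_1}\cdots l_{w_m}$. The Wick word $W_w\in\M$ is determined by
$W_w\Omega=e_w$. It satisfies $W_w^*=W_{\bar w}$ and the standard formulas
\cite{BKS97}
\begin{equation}\label{eq:wick}
 W_w=\sum_{w=a\bar b}l_al_b^*,
 \qquad
 W_wW_{w'}=\sum_{w=a\bar b,\ w'=bc}W_{ac}.
\end{equation}
Each $x\in\M_k$ has an $L_2$-expansion $x=\sum_w\hat x(w)\otimes W_w$ with
$\hat x(w)\in M_k(\C)$. Operators on $\Fock$ are amplified to $\C^k\otimes\Fock$
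without change of notation.

Since $[r_i^*,s_j]=\delta_{ij}P_\Omega$, the free difference quotients of a
polynomial are the commutators
\[
 \partial_ix=[r_i^*,x].
\]
We take this as the definition for every $x\in\M_k$. Clearly $\partial_i$ is a
derivation.

We use one fact about double operator integrals \cite{BiS03}. Let $A,B$ be bounded
self-adjoint operators, let $T$ be bounded with $AT-TB\in S_2$, and let
$f:\R\to\C$ be $C^1$. Then $f(A)T-Tf(B)$ is the image of $AT-TB$ under the double
operator integral whose symbol is the divided difference
$f^{[1]}(s,t)=(f(s)-f(t))/(s-t)$. In particular,
\begin{equation}\label{eq:doi}
 \|f(A)T-Tf(B)\|_{S_2}\leq\|f'\|_\infty\|AT-TB\|_{S_2},
\end{equation}
with the supremum taken over an interval containing both spectra. Hence
$f(x)\in\D_k$ whenever $x=x^*\in\D_k$.

\subsection{Lipschitz constants}

Write $P_\Omega=\iota\iota^*$, where $\iota\xi=\xi\otimes\Omega$ for
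$\xi\in\C^k$. For $a,b\in\M_k$ we have $\|a\iota\|_{S_2}=\|a\|_2$ and
$\|\iota^*b\|_{S_2}=\|b\|_2$. Therefore
\begin{equation}\label{eq:rank-k}
 \|aP_\Omega b\|_{S_2}\leq\|a\|_2\|b\|_2,
\end{equation}
with equality when $k=1$. By the Leibniz rule, every polynomial has a finite
Lipschitz constant.

For a linear pencil, $\partial_ix=\iota A_i\iota^*$. The left side of
\eqref{eq:lip} is then $\sum_i\Tr(\alpha A_i\beta A_i)$, where
$\alpha=\iota^*a^*a\iota$ and $\beta=\iota^*bb^*\iota$ are positive matrices of
traces $\|a\|_2^2$ and $\|b\|_2^2$. Diagonalizing $\alpha$ and $\beta$ gives
\eqref{eq:weak-variance}.

\subsection{The isoperimetric profile}

For $0\leq\theta\leq\pi$ one has $\Phi(-2\cos\theta)=v(\theta)$ and
$\Phi'(-2\cos\theta)=\frac1\pi\sin\theta$. Thus
\begin{equation}\label{eq:profile}
 \I(\Phi(a))=\pi^2\Phi'(a)^2,\qquad |a|\leq2 .
\end{equation}

\begin{lemma}\label{lem:subadditive}
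If $(a_j)$ is an absolutely summable real sequence, then
\[
 \I\Bigl(\sum_ja_j\Bigr)\leq\sum_j\I(a_j).
\]
Equality holds if and only if at most one $a_j$ is not an integer.
\end{lemma}

\begin{proof}
The function $\I$ is continuous, even and $1$-periodic, and $\I(0)=0$. Since
$v'(\theta)=\frac2\pi\sin^2\theta$, we have $\I'(v(\theta))=\pi\cot\theta$ for
$0<\theta<\pi$. So $\I$ is strictly concave on $[0,1]$.

Let $a,b\in(0,1)$. If $a+b\leq1$, strict concavity gives
$\I(a)>\frac a{a+b}\I(a+b)$, and similarly for $b$. Hence
$\I(a+b)<\I(a)+\I(b)$. If $a+b>1$, the same inequality follows by replacing $a,b$
with $1-a,1-b$. By periodicity it holds for all noninteger $a,b$, and it becomes an
equality when $a$ or $b$ is an integer. Induction and continuity give the
inequality for series. If two terms are not integers, grouping them first makes it
strict.
\end{proof}

\section{The volume formula}\label{sect:volume}

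The $r_i$ are isometries with orthogonal ranges, and
$\sum_ir_ir_i^*=1-P_\Omega$. Hence
\[
 \pi'(x)=\sum_ir_ixr_i^*
\]
is a normal $*$-homomorphism with $\pi'(1)=1-P_\Omega$. Put $q(x)=x-\pi'(x)$. Note
that $q(x^*)=q(x)^*$ and $q(1)=P_\Omega$.

\begin{lemma}\label{lem:hankel}
For $x\in\M_k$, the block matrix of $q(x)$ in the basis $(e_w)$ is
$\bigl(\hat x(a\bar b)\bigr)_{a,b}$. Moreover,
\begin{equation}\label{eq:energy}
 \E(x)=\sum_w|w|\,\|\hat x(w)\|_{S_2}^2,
 \qquad
 \|q(x)\|_{S_2}^2=\|x\|_2^2+\E(x),
\end{equation}
and, for $x,y,z\in\D_k$,
\begin{equation}\label{eq:cubic-identity}
 \Tr\bigl(q(x)q(y)q(z)\bigr)=\tau_k(xyz).
\end{equation}
\end{lemma}

\begin{proof}
The operator $l_al_b^*$ sends $e_{bc}$ to $e_{ac}$ for every word $c$, and kills
the other basis vectors. The operator $\sum_ir_il_al_b^*r_i^*$ does the same,
except that it also kills $e_b$. Their difference is the matrix unit
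$|e_a\rangle\langle e_b|$. By \eqref{eq:wick}, the first assertion holds for Wick
words. It extends to $\M_k$ by weak$^*$ continuity.

A word $w$ has $|w|+1$ factorizations $w=a\bar b$, and $|w|$ of them have
$a\neq\emptyset$. Since $\partial_ix=r_i^*q(x)$, we have
$\E(x)=\|(1-P_\Omega)q(x)\|_{S_2}^2$. This proves \eqref{eq:energy}.

For finite sums of Wick words, the product formula in \eqref{eq:wick} and the
relation $\tau(W_wW_{w'})=\delta_{\bar w,w'}$ give
\[
 \tau_k(xyz)=\sum_{a,b,c}
 \Tr\bigl(\hat x(a\bar b)\,\hat y(b\bar c)\,\hat z(c\bar a)\bigr),
\]
which is \eqref{eq:cubic-identity}. If two of the variables are fixed in $\D_k$,
both sides of \eqref{eq:cubic-identity} are continuous in the third for the norm
$\|q(\cdot)\|_{S_2}$. Finite sums of Wick words are dense for this norm by
\eqref{eq:energy}. We may therefore pass to the limit in one variable at a time.
\end{proof}

\begin{proposition}[Volume formula]\label{prop:volume}
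Let $x=x^*\in\D_k$ and $g=e^{-2i\pi'(x)}e^{2ix}$. Then $g-1\in S_2$. Let
$e^{2i\theta_j}$, with $\theta_j\in(-\frac\pi2,\frac\pi2]$, be the eigenvalues of
$g$ different from $1$, repeated according to multiplicity. Their number is the
rank of $q(e^{2ix}-1)$, and
\begin{gather}
 \sum_j\sin^2\theta_j=\tau_k(\sin^2x)+\frac14\E(e^{2ix}),\label{eq:area}\\
 \sum_jv(\theta_j)-\tau_k(v(x))\in\Z .\label{eq:volume}
\end{gather}
\end{proposition}

\begin{proof}
For $t\in\R$, set
\[
 u_t=e^{2itx},\qquad \tilde u_t=e^{2it\pi'(x)},\qquad g_t=\tilde u_t^*u_t .
\]
Since $\pi'$ is a homomorphism, $\tilde u_t-1=\pi'(u_t-1)$. Hence
\begin{equation}\label{eq:difference}
 \tilde u_t(g_t-1)=u_t-\tilde u_t=q(u_t-1),
\end{equation}
and this operator is Hilbert--Schmidt because $u_t\in\D_k$. The statement about the
rank follows. Using $|e^{2i\theta}-1|^2=4\sin^2\theta$ and \eqref{eq:energy}, we get
\[
 4\sum_j\sin^2\theta_j=\|q(u_1-1)\|_{S_2}^2
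 =4\tau_k(\sin^2x)+\E(u_1),
\]
which is \eqref{eq:area}. In particular, $\sum_j|v(\theta_j)|<\infty$.

To prove \eqref{eq:volume} we differentiate in $t$. We have
$\dot g_t=2i\tilde u_t^*q(x)u_t$, so $t\mapsto g_t-1$ is $C^1$ with values in
$S_2$, and
\[
 g_t^*\dot g_t=2iu_t^*q(x)u_t .
\]
By \eqref{eq:difference},
\[
 u_t(2-g_t-g_t^*)u_t^*=(u_t-\tilde u_t)(u_t-\tilde u_t)^*
 =q(u_t-1)\,q(u_t^*-1).
\]
Let $\Delta(g_t)$ be the number $\exp\bigl(2\pi i\sum_jv(\theta_j)\bigr)$ formed
from the eigenvalues of $g_t$. Lemma~\ref{lem:det} in the appendix and
\eqref{eq:cubic-identity} give
\begin{align*}
 \Delta(g_t)^{-1}\frac d{dt}\Delta(g_t)
 &=\frac12\Tr\bigl((2-g_t-g_t^*)g_t^*\dot g_t\bigr)\\
 &=i\Tr\bigl(q(u_t-1)\,q(u_t^*-1)\,q(x)\bigr)\\
 &=4i\,\tau_k\bigl(x\sin^2(tx)\bigr)
 =2\pi i\,\frac d{dt}\tau_k(v(tx)).
\end{align*}
As $\Delta(g_0)=1$, it follows that
$\Delta(g_1)=\exp\bigl(2\pi i\,\tau_k(v(x))\bigr)$. This is \eqref{eq:volume}.
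\end{proof}

\section{The Bobkov inequality and its extremizers}\label{sect:bobkov}

\begin{proof}[Proof of Theorem~\ref{thm:bobkov}]
By \eqref{eq:volume}, the periodicity of $\I$, Lemma~\ref{lem:subadditive} and
\eqref{eq:area},
\[
 \I\bigl(\tau_k(v(x))\bigr)=\I\Bigl(\sum_jv(\theta_j)\Bigr)
 \leq\sum_j\sin^2\theta_j
 =\tau_k(\sin^2x)+\frac14\E(e^{2ix}).
\]
None of the $v(\theta_j)$ is an integer. So equality holds if and only if $q(y)$
has rank at most one, where $u=e^{2ix}$ and $y=u-1$.

Let $k=1$, and suppose that $q(y)$ has rank one. Then $u\neq1$, so
$c=\hat y(\emptyset)=\tau(u)-1\neq0$. The $2\times2$ minors of $q(y)$ vanish, and
Lemma~\ref{lem:hankel} gives $c\,\hat y(ab)=\hat y(a)\hat y(b)$ for all words
$a,b$. Thus
\[
 \hat y(w)=c\,z_{w_1}\cdots z_{w_m},\qquad z_i=\hat y(i)/c .
\]
Since $y\in L_2$, the vector $z$ lies in $\ell_2(I)$ and $\|z\|<1$. Put
$\kappa=|c|^2/(1-\|z\|^2)>0$. By \eqref{eq:wick}, the component of length two of
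the identity $y+y^*+yy^*=0$ is
\[
 (c+\kappa)\,z\otimes z+\kappa\,z\otimes\bar z
 +(\bar c+\kappa)\,\bar z\otimes\bar z=0 .
\]
Hence $z$ and $\bar z$ are linearly dependent. We may write $z=\zeta\alpha$, with
$\alpha$ a real unit vector and $|\zeta|<1$. Let $s=\sum_i\alpha_is_i$. A direct
computation gives
\begin{equation}\label{eq:poisson}
 (1-\zeta s+\zeta^2)\sum_{m\geq0}\zeta^m\alpha^{\otimes m}=\Omega,
\end{equation}
so that $y=c\,(1-\zeta s+\zeta^2)^{-1}$.

If $\zeta=0$, then $u$ is a unimodular constant other than $1$, and it has the
stated form with $\ell$ constant. Otherwise $u=(s-\omega')(s-\omega)^{-1}$, where
$\omega=\zeta+\zeta^{-1}$ and $\omega'\neq\omega$. Since $u$ is unitary,
$|t-\omega'|=|t-\omega|$ on $[-2,2]$. This forces $\omega'=\bar\omega$, and we take
$\ell=(s-\operatorname{Re}\omega)/\operatorname{Im}\omega$.

Conversely, let $u=(\ell+i)(\ell-i)^{-1}$. Every nonreal number has the form
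$\zeta+\zeta^{-1}$ with $|\zeta|<1$. So $y=2i(\ell-i)^{-1}$ is a multiple of
$(1-\zeta s+\zeta^2)^{-1}$ for suitable $\zeta$ and $s$, with $\zeta=0$ if $\ell$
is constant. By \eqref{eq:poisson} and Lemma~\ref{lem:hankel}, $q(y)$ has rank one,
and equality holds. For nonconstant $\ell$ we have $\E(u)>0$, so the constant
$\frac14$ cannot be lowered.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limits}]
Suppose that $x_n\to\pi p$ in $L_2$. The functions $v$ and $\sin^2$ are Lipschitz,
so $\tau(v(x_n))\to\tau(p)$ and $\tau(\sin^2x_n)\to0$. Hence \eqref{eq:bobkov}
gives $\Per(p)\geq\I(\tau(p))$. For $p=\1_{s_i\leq a}$, the elements
$x_n=\arccot(n(s_i-a))$ converge to $\pi p$ and give equality in
\eqref{eq:bobkov}. So $\Per(p)=\I(\tau(p))$.

Next, apply \eqref{eq:bobkov} to $\varepsilon x$. By \eqref{eq:difference} and
\eqref{eq:doi}, the right side is at most $\varepsilon^2\|q(x)\|_{S_2}^2$. Near
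zero, $v(\theta)=\frac2{3\pi}\theta^3+O(\theta^5)$ and
$\I(a)\sim(\frac{3\pi}2|a|)^{2/3}$. So the left side is
$\varepsilon^2|\tau(x^3)|^{2/3}+o(\varepsilon^2)$. Letting $\varepsilon\to0$ gives
\eqref{eq:cubic}.
\end{proof}

\section{The isoperimetric inequality}\label{sect:iso}

We apply the Bobkov inequality to functions of $x$ that have the same shape as its
extremizers. For $\lambda\in\R$, $\varepsilon>0$ and a finite measure $\mu$ on
$\R$, put
\[
 \theta_{\lambda,\varepsilon}(t)=\arccot\frac{t-\lambda}\varepsilon,
 \qquad
 p_\mu(\lambda,\varepsilon)
 =\int\frac{\varepsilon}{(t-\lambda)^2+\varepsilon^2}\,d\mu(t).
\]

\begin{lemma}\label{lem:comparison}
Let $\mu$ be a compactly supported measure of mass $k$, and let $L\geq0$. Suppose
that, for all $\lambda\in\R$ and $\varepsilon>0$,
\begin{equation}\label{eq:poisson-bound}
 \I\Bigl(\int v\circ\theta_{\lambda,\varepsilon}\,d\mu\Bigr)
 \leq\varepsilon\,p_\mu(\lambda,\varepsilon)+L^2p_\mu(\lambda,\varepsilon)^2 .
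\end{equation}
Then $N(\lambda)=\mu((-\infty,\lambda])$ satisfies
\begin{equation}\label{eq:density}
 \I(N(\lambda))\leq\pi^2L^2N'(\lambda)^2\quad\text{for almost every }\lambda,
\end{equation}
and $\mu=\sum_{j=1}^k(F_j)_*\sigma$ with $F_j$ as in Theorem~\ref{thm:iso}.
\end{lemma}

\begin{proof}
Let $\lambda$ be a point at which $N$ has a finite derivative. By Fatou's theorem
on Poisson integrals, $p_\mu(\lambda,\varepsilon)\to\pi N'(\lambda)$ as
$\varepsilon\to0$. Since $\mu(\{\lambda\})=0$, dominated convergence gives
$\int v\circ\theta_{\lambda,\varepsilon}\,d\mu\to N(\lambda)$. This proves
\eqref{eq:density}.

For $1\leq j\leq k$ and $|a|<2$, set
\[
 F_j(a)=\inf\{\lambda:N(\lambda)\geq j-1+\Phi(a)\}.
\]
These are the consecutive pieces of the quantile function of $\mu$. They are
nondecreasing, $\sup F_j\leq\inf F_{j+1}$, and $\mu=\sum_j(F_j)_*\sigma$.

It remains to prove the Lipschitz bound. Let $-2<a<b<2$. For $\lambda$ in the open
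interval $J=(F_j(a),F_j(b))$, we have $\Phi(a)\leq N(\lambda)-j+1<\Phi(b)$. Thus
\[
 G(\lambda)=\Phi^{-1}\bigl(N(\lambda)-j+1\bigr)
\]
is a nondecreasing function from $J$ to $[a,b]$. By \eqref{eq:density},
\eqref{eq:profile} and periodicity, $LN'\geq\Phi'(G)$ almost everywhere on $J$.
Equivalently, $LG'\geq1$. The increment of a monotone function is at least the
integral of its derivative, so
\[
 F_j(b)-F_j(a)\leq L\int_JG'\leq L(b-a).
\]
Finally, extend $F_j$ to $[-2,2]$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $R=(x-\lambda-i\varepsilon)^{-1}$ and $p=p_{\mu_x}(\lambda,\varepsilon)$. Then
\[
 e^{2i\theta_{\lambda,\varepsilon}(x)}=1+2i\varepsilon R,
 \qquad
 \varepsilon\|R\|_2^2=p,
 \qquad
 \tau_k\bigl(\sin^2\theta_{\lambda,\varepsilon}(x)\bigr)=\varepsilon p .
\]
Since $\partial_iR=-R(\partial_ix)R$, the definition \eqref{eq:lip} gives
\begin{equation}\label{eq:resolvent}
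 \frac14\E\bigl(e^{2i\theta_{\lambda,\varepsilon}(x)}\bigr)
 =\varepsilon^2\sum_i\|R(\partial_ix)R\|_{S_2}^2\leq L^2p^2 .
\end{equation}
Theorem~\ref{thm:bobkov}, applied to $\theta_{\lambda,\varepsilon}(x)\in\D_k$, now
gives \eqref{eq:poisson-bound}. Lemma~\ref{lem:comparison} yields
\eqref{eq:bands}.

Let $k=1$ and $L\leq1$, and suppose that $\tau(\1_{x\leq\lambda})\geq\Phi(a)$. Then
$F_1(a)\leq\lambda$. Hence $F_1(t)\leq\lambda+r$ for all $t\in[-2,2]$ with
$t\leq a+r$, which proves \eqref{eq:iso}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The spectrum of $x$ is the support of $\mu_x$, which is the interval
$F_1([-2,2])$. On a compact subset of its interior, $N$ stays away from $0$ and
$1$. So (1) follows from \eqref{eq:density}. Assertion (2) and the inequality in
(3) hold because $F_1$ is $L$-Lipschitz.

If $\lambda_+-\lambda_-=4L$, then $F_1$ is affine with slope $L$, and $x$ has
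variance $L^2$. By \eqref{eq:energy}, and by \eqref{eq:lip} with $a=b=1$,
\[
 L^2=\sum_{w\neq\emptyset}|\hat x(w)|^2\leq\sum_w|w|\,|\hat x(w)|^2\leq L^2 .
\]
Thus $\hat x(w)=0$ for $|w|\geq2$. Conversely, $\beta+\sum_i\alpha_is_i$ has
Lipschitz constant $\|\alpha\|$, and its spectrum has length $4\|\alpha\|$.
\end{proof}

\section{Uniformly convex potentials}\label{sect:gibbs}

We approximate a free Gibbs law by Lipschitz images of semicircular families. The
use of the Langevin equation to transfer properties of semicircular families in
this way goes back to \cite{GS09}; see also \cite{DGS17}. Here we need the sharp
Lipschitz constant, and Theorem~\ref{thm:iso} itself provides the bound in operator
norm that keeps the approximation stable.

\subsection{A contraction principle}

Let $Y$ be a self-adjoint tuple, $P$ a self-adjoint matrix polynomial, and
$g\in C^1$. We define $(\partial_jg(P))(Y)$ by applying the double operator
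integral with symbol $g^{[1]}$ to $(\partial_jP)(Y)$. This agrees with the
algebraic definition when $g$ is a polynomial, and
\begin{equation}\label{eq:C1}
 \E_Y(g(P))\leq\|g'\|_\infty^2\,\E_Y(P).
\end{equation}

Write $(a\otimes b)\#T=aTb$, which defines an action of the algebraic tensor
product $\M\otimes\M^{\mathrm{op}}$ on $S_2$. Let $Y=(Y_1,\dots,Y_n)$ be
self-adjoint polynomials in the $s_i$. We say that $Y$ has \emph{Jacobian bound}
$c$ if
\begin{equation}\label{eq:jacobian}
 \sum_i\Bigl\|\sum_j\Xi_j\#\partial_iY_j\Bigr\|_{S_2}^2
 \leq c\sum_j\|\Xi_j\|_2^2,
 \qquad \Xi_1,\dots,\Xi_n\in\M\otimes\M^{\mathrm{op}} .
\end{equation}

\begin{lemma}\label{lem:contraction}
If $Y$ has Jacobian bound $c$, then $\|Y_j-\tau(Y_j)\|\leq4\sqrt c$ for every $j$.
Moreover, \eqref{eq:gibbs} holds with $Y$ in place of $Z$ and $c$ in place of
$1/K$.
\end{lemma}

\begin{proof}
Taking a single nonzero $\Xi_j=a\otimes b$ shows that $\Lip(Y_j)\leq\sqrt c$. So
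Theorem~\ref{thm:iso} gives the first assertion. The chain rule and
\eqref{eq:jacobian}, applied to each matrix entry, give $\E(Q(Y))\leq c\,\E_Y(Q)$
for every matrix polynomial $Q$. By \eqref{eq:doi} and \eqref{eq:C1}, this extends
to $Q=g(P)$ with $g\in C^1$, since $g$ is a $C^1$-limit of polynomials on compact
intervals. Take $g=e^{2if}$ and apply Theorem~\ref{thm:bobkov} to $f(P(Y))$.
\end{proof}

\subsection{The discretized Langevin equation}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
For a tuple $Y$, write $\|Y\|=\max_j\|Y_j\|$ and $\|Y\|_2^2=\sum_j\|Y_j\|_2^2$. Let
$(Z_t)$ be the stationary solution of \eqref{eq:langevin}, and set
\[
 \rho=\|Z_0\|_2,\qquad
 R=\max\bigl\{\|Z_0\|,\ 4\sqrt{2/K}+2\rho+1\bigr\}.
\]

We first record two consequences of convexity. Let $Y$ be a self-adjoint tuple with
$\|Y\|\leq R$ in a tracial algebra $\mathcal N$, and put
$H_{jl}=(\partial_lD_jV)(Y)$. The operator
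\[
 T:(\eta_l)_l\longmapsto\Bigl(\sum_lH_{jl}\#\eta_l\Bigr)_j
\]
on $L_2(\mathcal N)^n$ is the complexified Hessian of $\tau\circ V$ at $Y$. So it is
self-adjoint and $K\leq T\leq B$, where $B$ depends only on $V$ and $R$. Fix
$0<h\leq1/B$, and put
\[
 \gamma=1-\frac{hK}2,\qquad\Psi(Y)=Y-\frac h2DV(Y).
\]
Then $\|1-\frac h2T\|\leq\gamma$. Hence $\Psi$ is $\gamma$-Lipschitz for
$\|\cdot\|_2$ on the convex set $\{\|Y\|\leq R\}$.

Now enlarge $\mathcal N$ by a free semicircular element $s'$. The map
$a\otimes b\mapsto as'b$ embeds the bimodule
$L_2(\mathcal N)\otimes L_2(\mathcal N)$ isometrically in the new $L_2$-space.
Restricting $T$ to $n$ copies of this bimodule, we obtain
\begin{equation}\label{eq:hessian}
 \Bigl\|1-\frac h2H\Bigr\|_{M_n(\mathcal N\bar\otimes\mathcal N^{\mathrm{op}})}
 \leq\gamma .
\end{equation}

Define
\[
 Y^0=0,\qquad Y^{m+1}=\Psi(Y^m)+S_{(m+1)h}-S_{mh}.
\]
The components of the normalized increments $h^{-1/2}(S_{(m+1)h}-S_{mh})$ form a
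free semicircular family, which we take as $(s_i)$. Each $Y^m$ is a polynomial in
the first $m$ increments. By \eqref{eq:langevin}, the tuples $Z_{mh}$ satisfy the
same recursion up to an error of $L_2$-norm at most $Ch^{3/2}$, with $C$
independent of $m$ and $h$. Indeed, $\|Z_t-Z_{mh}\|_2=O(\sqrt h)$ for
$0\leq t-mh\leq h$, and $DV$ is $B$-Lipschitz for $\|\cdot\|_2$ on
$\{\|Y\|\leq R\}$. Assume also that $2C\sqrt h\leq K$, and put
\[
 c_h=\frac1{K(1-hK/4)}\leq\frac2K,
 \qquad\text{so that}\qquad \gamma^2c_h+h=c_h .
\]
We claim that, for every $m$,
\begin{enumerate}
\item[(a)] $Y^m$ has Jacobian bound $c_h$;
\item[(b)] $\|Y^m-Z_{mh}\|_2\leq\gamma^m\rho+2C\sqrt h/K$;
\item[(c)] $\|Y^m\|\leq R$.
\end{enumerate}

These hold for $m=0$. Suppose that they hold for $m$, and let $H$ be evaluated at
$Y^m$. If $s_i$ belongs to one of the first $m$ increments, then
\[
 \partial_iY_j^{m+1}=\sum_l\Bigl(\delta_{jl}-\frac h2H_{jl}\Bigr)\#\partial_iY_l^m .
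\]
If $s_i$ is the $l$-th component of the next increment, then
$\partial_iY_j^{m+1}=\sqrt h\,\delta_{jl}P_\Omega$. All other derivatives vanish.
Regard $\Xi=(\Xi_j)$ as a row vector. By (a) and \eqref{eq:hessian}, the left side
of \eqref{eq:jacobian} for $Y^{m+1}$ is at most
\[
 c_h\Bigl\|\Xi\Bigl(1-\frac h2H\Bigr)\Bigr\|_2^2+h\|\Xi\|_2^2
 \leq(\gamma^2c_h+h)\|\Xi\|_2^2=c_h\|\Xi\|_2^2 .
\]
This is (a) for $m+1$. Next, by (c) and the contraction property of $\Psi$,
\[
 \|Y^{m+1}-Z_{(m+1)h}\|_2\leq\gamma\|Y^m-Z_{mh}\|_2+Ch^{3/2},
\]
which gives (b) for $m+1$. In particular $|\tau(Y_j^{m+1})|\leq2\rho+1$, and
Lemma~\ref{lem:contraction} gives (c) for $m+1$. The claim follows.

Let $h\to0$ and $mh\to\infty$. By (b) and (c), all joint moments of $Y^m$ converge
to those of $Z$. By Lemma~\ref{lem:contraction}, \eqref{eq:gibbs} holds for $Y^m$
with the constant $c_h$, and $c_h\to1/K$. On $\{\|Y\|\leq R\}$, the two traces and
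the energy in \eqref{eq:gibbs} are uniform limits of polynomials in the moments of
$Y$; for the energy, use \eqref{eq:C1}. Hence \eqref{eq:gibbs} holds for $Z$.

Finally, take $f=\theta_{\lambda,\varepsilon}$. The computation
\eqref{eq:resolvent} gives \eqref{eq:poisson-bound} for $\mu_x$ with
$L=K^{-1/2}\Lip_Z(P)$, and Lemma~\ref{lem:comparison} applies. When
$V=\frac K2\sum_jX_j^2$, we may take $Z_j=K^{-1/2}s_j$. Optimality then follows from
Theorems~\ref{thm:iso} and~\ref{thm:bobkov}.
\end{proof}

\section{Free groups}\label{sect:group}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Let $(g_i)_{i\in I}$ be the free generators of $\F$, and put
$\varphi(t)=e^{2\pi i\Phi(t)}$. The elements $\varphi(s_i)$ are free Haar
unitaries, so $\lambda_{g_i}\mapsto\varphi(s_i)$ defines a trace-preserving
embedding of $L(\F)$ in $\M$. The function $\varphi$ is $C^1$ and
$|\varphi'|\leq2$.

Identify $S_2$ with $L_2(\M\bar\otimes\M^{\mathrm{op}})$. Then
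$\partial_i\lambda_{g_j}=\delta_{ij}T_i$, where
$T_i=\varphi^{[1]}(s_i\otimes1,1\otimes s_i)$ is an element of
$\M\bar\otimes\M^{\mathrm{op}}$ of norm at most $2$. Under this identification
$\Xi\#T_i$ is the product $\Xi T_i$, so
\begin{equation}\label{eq:haar}
 \|\Xi\#T_i\|_{S_2}\leq2\|\Xi\|_2,
 \qquad\Xi\in\M\otimes\M^{\mathrm{op}} .
\end{equation}

Let $\nabla_i$ be the derivation of $\C[\F]$ with
$\nabla_i\lambda_{g_j}=\delta_{ij}1\otimes1$. Then
$\partial_iy=(\nabla_iy)\#T_i$ for $y\in\C[\F]$. Each occurrence of $g_i^{\pm1}$ in
the reduced word $g$ contributes to $\nabla_i\lambda_g$ one term
$\pm\lambda_a\otimes\lambda_b$, with $ag_ib=g$. Different occurrences give
different pairs $(a,b)$, and the pair determines $g$. So for fixed $i$ these terms
are orthonormal, and $\sum_i\|\nabla_iy\|_2^2=\E_\F(y)$. By \eqref{eq:haar},
\[
 \E(y)\leq4\,\E_\F(y).
\]
This extends entrywise to matrix coefficients. It then extends to all
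$y\in M_k(\C)\otimes L(\F)$ by truncating the Fourier series, since $\E$ is lower
semicontinuous on $L_2$ by \eqref{eq:energy}. The first assertion now follows from
Theorem~\ref{thm:bobkov}.

For $a,b\in\M_k$, apply \eqref{eq:haar} to each matrix entry and use
\eqref{eq:rank-k}. This gives
\[
 \|aT_ib\|_{S_2}\leq2\|aP_\Omega b\|_{S_2}\leq2\|a\|_2\|b\|_2 .
\]
By the Leibniz rule, $\Lip(A\otimes\lambda_g)\leq2|g|\,\|A\|$. Since $\Lip$ is a
seminorm, the second assertion follows from Theorem~\ref{thm:iso}.
\end{proof}

\appendix
\stepcounter{section}
\section*{Appendix. A regularized determinant}

For an invertible $g\in1+S_2$ with eigenvalues $z_j$, the Carleman determinant is
${\det}_2(g)=\prod_jz_je^{1-z_j}$. Along a $C^1$ path of invertible elements of
$1+S_2$, it is differentiable, with logarithmic derivative
$\Tr\bigl((g_t^{-1}-1)\dot g_t\bigr)$; see \cite[Chapter~IV]{GK69}.

\begin{lemma}\label{lem:det}
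For a unitary $g\in1+S_2$ with eigenvalues $e^{2i\theta_j}$,
$\theta_j\in(-\frac\pi2,\frac\pi2]$, put
$\Delta(g)=\exp\bigl(2\pi i\sum_jv(\theta_j)\bigr)$. If $(g_t)$ is a path of
unitaries such that $t\mapsto g_t-1$ is $C^1$ in $S_2$, then
\[
 \Delta(g_t)^{-1}\frac d{dt}\Delta(g_t)
 =\frac12\Tr\bigl((2-g_t-g_t^*)g_t^*\dot g_t\bigr).
\]
\end{lemma}

\begin{proof}
For $z=e^{2i\theta}$,
\[
 e^{2\pi iv(\theta)}=z\,e^{-(z-z^{-1})/2}
 =z\,e^{1-z}\,e^{(z-1)(1-z^{-1})/2}.
\]
Taking the product over the eigenvalues gives
\[
 \Delta(g)={\det}_2(g)\,
 \exp\Bigl(\frac12\Tr\bigl((g-1)(1-g^{-1})\bigr)\Bigr).
\]
Both factors inside the trace are $C^1$ in $S_2$ along the path, and the derivative
of the trace is $\Tr\bigl((1-g_t^{-2})\dot g_t\bigr)$. The logarithmic derivative of
$\Delta(g_t)$ is therefore
\[
 \Tr\Bigl(\bigl(g_t^{-1}-\tfrac12-\tfrac12g_t^{-2}\bigr)\dot g_t\Bigr)
 =\frac12\Tr\bigl((2-g_t-g_t^{-1})g_t^{-1}\dot g_t\bigr).\qedhere
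\]
\end{proof}

\end{document}
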